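\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsthm,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\def\N{{\mathbb N}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\T{{\mathbb T}}
\def\O{\mathcal{O}}
\def\M{\mathcal{M}}
\def\X{\mathcal{X}}
\def\ov{\overline}
\def\eps{\varepsilon}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ini}{in}
\newcommand{\avol}{\widehat{\operatorname{vol}}}

\begin{document}

\title{Arithmetic holonomy bounds in several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section*{Introduction}

Let $V$ be a connected complex manifold of dimension $n$, with formal
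coordinates $x=(x_1,\dots,x_n)$ at a point $o$. These coordinates glue $V$
to $\Spf\Z[[x]]$. Extending the terminology of Bost and Charles \cite{BC},
we call the result a formal-analytic arithmetic variety. Its function field
$\M$ consists of the meromorphic functions on $V$ whose expansion at $o$
is a quotient of two power series with integer coefficients. We bound the
size of $\M$ in terms of two kinds of data.

The first kind is analytic. Let $\varphi$ be a holomorphic map from a
neighborhood of the closed unit polydisc in $\C^n$ to $V$, with
$\varphi(0)=o$. Suppose that $d\varphi(0)$ is lower triangular, with diagonal
entries of absolute values $e^{\rho_1},\dots,e^{\rho_n}$. The second kind is
arithmetic. Consider a dominant morphism $\alpha$ from our formal-analytic
variety to a projective arithmetic variety $\X$, and a hermitian line bundle
$\ov L$ on $\X$. It has an arithmetic volume $\avol(\ov L)$. It also has a
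characteristic $T(\ov L)$, which is the height of $\alpha(o)$ plus the mean
Nevanlinna characteristic of the discs
$\zeta\mapsto\alpha(\varphi(\zeta\theta))$, for $\theta$ in the unit
torus $\T^n$.

\begin{thm}\label{intro1}
If all $\rho_i$ are positive, then $\M$ is a finitely generated field, of
transcendence degree at most $n$. If $\X$ has relative dimension $n$, then
\begin{equation}\label{eq_intro1}
[\M:\Q(\X)]\cdot\avol(\ov L)\leq
\frac{\max\{T(\ov L),0\}^{n+1}}{\rho_1\cdots\rho_n}.
\end{equation}
\end{thm}

For $n=1$, finite generation and a sharp bound on the degree are due to Bost
and Charles \cite{BC}. Equality occurs in (\ref{eq_intro1}) in every
dimension, and with every value of the degree. We also treat targets of
smaller dimension, and families of discs that do not come from a polydisc.

The power series that occur in Diophantine problems usually have unbounded
denominators, and they need not be algebraic. In one variable, Calegari,
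Dimitrov and Tang \cite{CDT2} bound the rank of such series over $\Q(x)$ by
means of the Bost--Charles integral
$\iint_{\T^2}\log|\varphi(z)-\varphi(z')|$. For a map $\varphi$ to $\C^n$,
we define in Section~2 a number $B(\varphi)$ which is equal to this integral
when $n=1$. We write $[1,\dots,t]$ for the least common multiple of the
positive integers $\leq t$.

\begin{thm}\label{intro2}
Let $\varphi$ be as above, with values in $\C^n$, and let
$0\leq b_i<\rho_i$ for $1\le i\le n$. Suppose that
$f_1,\dots,f_m\in\Q[[x]]$ are linearly independent over $\Q(x)$, and that each
$f_l\circ\varphi$ is meromorphic near the closed unit polydisc. If the
denominator of the coefficient of $x^a$ in $f_l$ divides
$[1,\dots,b\cdot a]$ for all $a$ and $l$, then
\begin{equation}\label{eq_intro2}
m\leq\frac{B(\varphi)^n}{(\rho_1-b_1)\cdots(\rho_n-b_n)}.
\end{equation}
\end{thm}

Theorem~\ref{holonomy} sharpens this when the $f_l$ have denominators of
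different sizes.

Both proofs replace power series by their initial monomials. In the case of
Theorem~\ref{intro1}, Jensen's formula shows that if a small section of
$\ov L^{k}$ has initial term $cx^a$, then
\[
\log|c|+\rho\cdot a\leq k\,T(\ov L).
\]
The number of small sections is thus controlled by the volume of a simplex
in $\R^{n+1}$, and (\ref{eq_intro1}) appears in the limit $k\to\infty$.
De Fernex, Ein and Musta\c{t}\u{a} \cite{dFEM} bounded Samuel multiplicities
by the same steps: taking powers, passing to initial monomials, and comparing
unit cubes with a simplex. Leading coefficients of sections were related to
volumes by Witt Nystr\"om \cite{WN} and Yuan \cite{Yu}, and small sections on
formal-analytic surfaces were counted by Bost \cite{Bo2}. For
Theorem~\ref{intro2} we use an interpolation determinant, as in Laurent's
method \cite{La}.

The problem goes back to the rationality theorems of Borel, P\'olya and Dwork.
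Algebraicity criteria of this type, valid in several variables, were proved by
Andr\'e \cite{An} and Bost \cite{Bo1}, and the assertion on the transcendence
degree in Theorem~\ref{intro1} belongs to that circle of results. Recent
applications depend instead on precise bounds for the degree or the rank.
Such bounds are behind the proofs of the unbounded denominators conjecture
\cite{CDT1} and of the irrationality of $L(2,\chi_{-3})$ \cite{CDT2}; see
\cite{Li} for a survey. Although those proofs use auxiliary polynomials in many
variables, the bounds concern functions of one variable. Our purpose is to
find the corresponding sharp bounds in all dimensions. We know of no earlier
precise formulation of them, even as a conjecture.

\section{Upper bounds for the degree}

We keep the notation $V$, $o$ and $\M$ from the Introduction. We identify
$\widehat\O_{V,o}$ with $\C[[x]]$, and $T_oV$ with $\C^n$. The exponents
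$a\in\N^n$ are ordered first by their degree $|a|$, and then
lexicographically. The initial term $\ini(F)=cx^a$ of a nonzero series $F$ is
its term with the smallest exponent. For $\rho\in\R^n$ we put
\[
w_\rho(F)=\log|c|+\rho\cdot a.
\]
Since initial terms are multiplicative, both $\ini$ and $w_\rho$ extend to the
nonzero elements of $\Frac\C[[x]]$.

A \emph{family of discs} is a compactly supported Borel probability measure
$\sigma$ on the space of holomorphic maps $\gamma$ from a fixed disc of radius
$>1$ to $V$, with $\gamma(0)=o$. We say that $\sigma$ has \emph{slopes}
$\rho\in\R^n$ if
\begin{equation}\label{slopes}
\int\log|H(\gamma'(0))|\,d\sigma(\gamma)\geq w_\rho(H)
\end{equation}
for every nonzero homogeneous polynomial $H$. The \emph{boundary measure}
$\nu$ of $\sigma$ is the distribution of $\gamma(\zeta)$, with $\zeta$ uniform
on the unit circle. It has compact support.

For example, let $\varphi$ be as in the Introduction, and take the discs
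$\gamma(\zeta)=\varphi(\zeta\theta)$, with $\theta$ uniform on $\T^n$.
As $A=d\varphi(0)$ is lower triangular, $\ini(H)=cx^a$ implies that $H(Az)$
has initial term $c\prod_iA_{ii}^{a_i}z^a$. Jensen's inequality, applied
successively in $z_1,\dots,z_n$, then gives (\ref{slopes}) with
$\rho_i=\log|A_{ii}|$.

Let $N$ be a holomorphic line bundle on $V$ with a smooth hermitian metric.
A \emph{formal frame} of $N$ is a nonzero element $\eps$ of
$N_o\otimes\Frac\C[[x]]$. Write $\eps=u\eps'$, where $\eps'$ is a holomorphic
frame near $o$ with $\|\eps'(o)\|=1$, and set
\[
T_\sigma(N,\eps)=-w_\rho(u)+\int\Big(\int_{|\zeta|<1}
\log\frac1{|\zeta|}\;\gamma^*c_1(N)\Big)d\sigma(\gamma).
\]
This number does not depend on $\eps'$, and it is additive in tensor products.
By Jensen's formula, multiplying the metric by $e^{-q}$ adds $\int q\,d\nu$
to it. We use this rule to define $T_\sigma$ for all continuous metrics.

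Let $\X$ be an integral scheme, projective and flat over $\Z$, of relative
dimension $d\geq1$. A \emph{morphism} $\alpha$ to $\X$ consists of a morphism
$\widehat\alpha\colon\Spec\Z[[x]]\to\X$ and a holomorphic map $V\to\X(\C)$
which induce the same $\C[[x]]$-point of $\X$. We always assume that
$\widehat\alpha$ is dominant, so that $\Q(\X)\subseteq\M$. We denote by
$\deg\alpha$ the degree over $\Q(\X)$ of its algebraic closure in $\M$.

Let $\ov L$ be a line bundle on $\X$ with a continuous hermitian metric,
invariant under conjugation. Its arithmetic volume is
\[
\avol(\ov L)=\limsup_{k\to\infty}\frac{(d+1)!}{k^{d+1}}
\log\#\{s\in H^0(\X,L^k)\mid \|s\|_{\sup}\leq1\}.
\]
The module $\widehat\alpha^*L$ is free over $\Z[[x]]$, and its generator
$\eps$ is unique up to a series with constant term $\pm1$. We put
$T_\sigma(\ov L)=T_\sigma(\alpha^*L,\eps)$. Here the term
$-w_\rho(u)=-\log\|\eps(o)\|$ is the height of $\alpha(o)$.

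Fix now families of discs $\sigma_1,\dots,\sigma_s$ with slopes
$\rho^1,\dots,\rho^s\in\R_{>0}^n$. For $t\in\R^s$ and $1\leq d\leq n$, let
\[
\Phi_t(y)=\min_j\,(t_j-\rho^j\cdot y)
\quad\text{and}\quad
v_d(t)=\max_{\#I=d}\int_{\R_+^I}\max\{\Phi_t(y),0\}\,dy,
\]
where $\R_+^I$ runs over the $d$-dimensional faces of $\R_+^n$. The function
$v_d$ is continuous, and homogeneous of degree $d+1$.

\begin{thm}\label{main}
Suppose that $V$ carries families of discs as above, with $s\geq1$.
\begin{enumerate}
\item[(i)] The field $\M$ is finitely generated over $\Q$, of transcendence
degree at most $n$.
\item[(ii)] For every $\alpha$ and $\ov L$,
\[
\deg\alpha\cdot\avol(\ov L)\leq
(d+1)!\;v_d\big(T_{\sigma_1}(\ov L),\dots,T_{\sigma_s}(\ov L)\big).
\]
\end{enumerate}
\end{thm}

For a single family, $v_d$ is the volume of a simplex. This yields the next
statement, and with it Theorem~\ref{intro1}.

\begin{thm}\label{simplex}
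Let $\sigma$ be a family of discs with positive slopes, and let $\Pi$ be the
product of the $d$ smallest of them. Then
\begin{equation}\label{eq_simplex}
\deg\alpha\cdot\avol(\ov L)\cdot\Pi\leq\max\{T_\sigma(\ov L),0\}^{d+1}.
\end{equation}
If $\X_\Q$ is smooth, $L$ is ample, and the metric is smooth and
semipositive, then
\begin{equation}\label{eq_height}
\big(\deg\alpha\cdot L_\Q^d\cdot\Pi\big)^{1/d}\leq
\frac{d+1}{d}\,T_\sigma(\ov L)-\frac{\ov L^{\,d+1}}{d\,L_\Q^d}.
\end{equation}
\end{thm}

\begin{proof}
When $s=1$ we have $(d+1)!\,v_d(t)=\max\{t,0\}^{d+1}/\Pi$, which gives
(\ref{eq_simplex}). Under the additional hypotheses, the arithmetic
Hilbert--Samuel formula \cite[Theorem~1.4]{Zh} and Minkowski's theorem give
$\avol(\ov L)\geq\ov L^{\,d+1}$. Put
\[
h=\frac{\ov L^{\,d+1}}{(d+1)L_\Q^d}\quad\text{and}\quad
\beta=T_\sigma(\ov L)-h.
\]
Multiplying the metric by a constant $e^{-c}$ adds $c$ to both $h$ and
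$T_\sigma(\ov L)$. Therefore (\ref{eq_simplex}) implies
\[
(d+1)\deg\alpha\cdot L_\Q^d\cdot\Pi\cdot y\leq\max\{\beta+y,0\}^{d+1}
\]
for all $y>0$. This forces $\beta>0$, and the choice $y=\beta/d$ gives
(\ref{eq_height}).
\end{proof}

Theorem~\ref{main} rests on two lemmas. The first bounds the initial term of a
section by its boundary values.

\begin{lem}\label{schwarz}
Let $\sigma$ have slopes $\rho$ and boundary measure $\nu$, and let $N$ be a
line bundle with a continuous metric and a formal frame $\eps$. If a nonzero
section $\xi\in H^0(V,N)$ has the expansion $F\eps$, then
\[
w_\rho(F)\leq T_\sigma(N,\eps)+\int\log\|\xi\|\,d\nu.
\]
\end{lem}

\begin{proof}
The right hand side does not depend on the metric, so we may take the metric
to be smooth. Write $\eps=u\eps'$ as above, and let $H$ be the homogeneous part
of lowest degree of the power series $Fu$, say of degree $j$. Along a disc
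$\gamma$ we have
\[
\gamma^*\xi=\big(H(\gamma'(0))\,\zeta^j+O(\zeta^{j+1})\big)\gamma^*\eps'.
\]
We apply the Poisson--Jensen formula, and discard the contribution of the
zeros other than the origin. This gives
\[
\log|H(\gamma'(0))|\leq
\int_0^{1}\log\|\xi(\gamma(e^{2\pi i\vartheta}))\|\,d\vartheta
+\int_{|\zeta|<1}\log\frac1{|\zeta|}\;\gamma^*c_1(N).
\]
Integrate against $\sigma$, and use (\ref{slopes}) together with
$w_\rho(H)=w_\rho(F)+w_\rho(u)$.
\end{proof}

The second lemma turns such bounds into a count. Let
$C=\log2+\max_j\sum_i\rho^j_i$.

\begin{lem}\label{count}
Let $S\subseteq\Z[[x]]$ be nonempty, let $t\in\R^s$, and let $1\le d\le n$.
Suppose that every nonzero difference $F$ of two elements of $S$ satisfies
$w_{\rho^j}(F)\leq t_j$ for all $j$. If $d<n$, suppose also that the quotients
of these differences lie in a field of transcendence degree at most $d$
over $\Q$. Then
\[
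\log\#S\leq v_d(t_1+C,\dots,t_s+C).
\]
\end{lem}

\begin{proof}
Let $E\subset\N^n$ be the set of initial exponents of the nonzero differences.
If such a difference has initial term $cx^a$, then $c$ is a nonzero integer and
$\log|c|\leq\Phi_t(a)$. In particular $\Phi_t\geq0$ on $E$, so $E$ is finite.

Consider the elements of $S$ with prescribed coefficients at all exponents
smaller than $a$. Their coefficient at $a$ takes at most one value if
$a\notin E$, and at most $1+e^{\Phi_t(a)}$ values if $a\in E$. It follows that
\[
\log\#S\leq\sum_{a\in E}\big(\Phi_t(a)+\log2\big).
\]

We claim that the projection to some set $I$ of $d$ coordinates is injective
on $E$. This is clear if $d=n$. In general, elements of $\Frac\Z[[x]]$ with
linearly independent initial exponents are algebraically independent, since
distinct monomials in them have distinct initial exponents. Hence for $d<n$
the differences of points of $E$ span a space of dimension at most $d$, and the
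claim follows.

Let $a_I\in\R_+^I$ be the projection of $a\in E$. The unit cubes
$a_I+[0,1)^I$ are disjoint. Since the slopes are positive, every point $y$ of
such a cube satisfies
\[
\Phi_t(a)+\log2\leq\Phi_t(a_I)+\log2\leq\Phi_t(y)+C.
\]
Integrating over the cubes proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $K$ be the union of the supports of the boundary measures. We begin by
clearing denominators. Given $f_1,\dots,f_m\in\M$ and $\eta>0$, choose a nonzero
$g\in\Z[[x]]$ such that all $gf_l$ lie in $\Z[[x]]$. Let $D$ be the sum of the
polar divisors of the $f_l$ on $V$, and put $N=\O_V(D)$ and $\eps=1_D/g$. Then
each $gf_l\eps$ is a holomorphic section of $N$. We choose a metric for which
these sections have norm at most $\eta$ on $K$, and we call $(N,\eps,g)$ an
\emph{$\eta$-denominator} of the $f_l$.

Both assertions will follow from one estimate. Let $\M_0\subseteq\M$ be a
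subfield of finite transcendence degree $d\geq1$. Let $(N_1,\eps_1)$ be a
metrized line bundle with a formal frame, and put
$t_j=T_{\sigma_j}(N_1,\eps_1)$. Suppose that for each $k$ we have a nonempty set
$A_k\subseteq\Z[[x]]$ with two properties: it lies in a one-dimensional
$\M_0$-subspace of $\Frac\Z[[x]]$, and for $F\in A_k$ the product $F\eps_1^k$
is a holomorphic section of $N_1^k$, of norm at most $1$ on $K$. We claim that
if $f_1,\dots,f_m\in\M$ are algebraic and linearly independent over $\M_0$, then
\begin{equation}\label{basic}
m\log\#A_k\leq\big(v_{d'}(t)+o(1)\big)k^{d'+1},
\qquad d'=\min\{d,n\}.
\end{equation}

Indeed, let $(N_0,\eps_0,g_0)$ be a $\frac1{2m}$-denominator of the $f_l$, and
let
\[
S_k=\Big\{\sum_{l=1}^mg_0f_lF_l\;\Big|\;F_1,\dots,F_m\in A_k\Big\}
\subseteq\Z[[x]].
\]
By linear independence, $\#S_k=(\#A_k)^m$. If $F$ is a nonzero difference of
elements of $S_k$, then $F\eps_0\eps_1^k$ is a section of $N_0\otimes N_1^k$
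of norm at most $1$ on $K$. Lemma~\ref{schwarz} gives
\[
w_{\rho^j}(F)\leq kt_j+T_{\sigma_j}(N_0,\eps_0).
\]
The quotients of these differences lie in $\M_0(f_1,\dots,f_m)$, which has
transcendence degree $d$. Thus (\ref{basic}) follows from Lemma~\ref{count},
because $v_{d'}$ is continuous and homogeneous.

We now prove (i). Let $u_1,\dots,u_d\in\M$ be algebraically independent, with
$d\geq1$, and put $u_0=1$ and $\M_0=\Q(u_1,\dots,u_d)$. Let
$(N_1,\eps_1,g_1)$ be an $e^{-1}$-denominator of $u_0,\dots,u_d$. Take for $A_k$
the set of series $G(g_1u_0,\dots,g_1u_d)$, where $G$ is a form of degree $k$
with integer coefficients of absolute value at most $e^k/\binom{k+d}{d}$. This
set has the two required properties, and $\log\#A_k\sim k^{d+1}/d!$. From
(\ref{basic}) with $m=1$ and $f_1=1$ we get $d\leq n$. We may therefore take
$u_1,\dots,u_d$ to be a transcendence basis of $\M$, and then (\ref{basic})
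gives $[\M:\M_0]\leq d!\,v_d(t)$. If $\M$ contains no transcendental element,
then $\M=\Q$, since $\Q$ is algebraically closed in $\Frac\Q[[x]]$.

For (ii), we know by now that $d\leq n$. Take $\M_0=\Q(\X)$ and
$N_1=\alpha^*L$, let $\eps_1$ generate $\widehat\alpha^*L$, and put
\[
A_k=\{\widehat\alpha^*\xi/\eps_1^k\mid \xi\in H^0(\X,L^k),\
\|\xi\|_{\sup}\leq1\}.
\]
Since $\widehat\alpha$ is dominant, distinct sections give distinct series.
Multiplying (\ref{basic}) by $(d+1)!/k^{d+1}$, with $m=\deg\alpha$, and letting
$k\to\infty$, we obtain the desired inequality.
\end{proof}

The constant in (\ref{eq_simplex}) cannot be improved.

\begin{thm}\label{equality}
For all $n\geq d\geq1$ and $m\geq1$, there is an example with $\deg\alpha=m$
and $\avol(\ov L)>0$ in which \eqref{eq_simplex} is an equality.
\end{thm}

\begin{proof}
Write $m=q_1\cdots q_d$ with $q_i$ positive integers. Let $V=\C^n$ and
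$\varphi(z)=(e^{\rho_i}z_i)_i$, where $\rho_i=1/q_i$ for $i\leq d$ and
$\rho_i=1$ for $i>d$. Then $\Pi=1/m$. The morphism
$\alpha=(1:x_1^{q_1}:\dots:x_d^{q_d})$ to $\P^d_\Z$ has $\deg\alpha\geq m$.
We give $L=\O(1)$ the metric
\[
\|\ell\|=\frac{|\ell(X)|}{\max\{e|X_0|,|X_1|,\dots,|X_d|\}}.
\]
The generator $X_0$ of $\widehat\alpha^*L$ has constant norm $e^{-1}$ on the
image of the polydisc, so $T_\sigma(\ov L)=1$. A monomial $X^c$ has sup norm
$e^{-c_0}$. Hence a form of degree $k$ has norm at most $1$ if, for every $c$,
its coefficient at $X^c$ has absolute value at most $e^{c_0}/\binom{k+d}{d}$.
Counting these forms gives $\avol(\ov L)\geq1$. By (\ref{eq_simplex}), this and
$\deg\alpha\geq m$ are both equalities.
\end{proof}

We close the section with two applications. The first gives an intrinsic
criterion for finite generation.

\begin{cor}
If every vector $\theta\in\T^n\subset T_oV$ has Kobayashi--Royden length less
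than $1$, then $\M$ is finitely generated over $\Q$.
\end{cor}

\begin{proof}
The hypothesis says that $\theta=\gamma'(0)$ for a holomorphic map $\gamma$
from a disc of radius $R>1$ to $V$. By Royden's extension theorem \cite{Ro},
for $1<R'<R$ the map $\gamma$ extends to a holomorphic map $\Gamma$ from the
product of the disc of radius $R'$ and an $(n-1)$-dimensional polydisc, with
$d\Gamma(0)$ invertible. For $\theta'$ near $\theta$, the maps
$\zeta\mapsto\Gamma(\zeta\,d\Gamma(0)^{-1}\theta')$ are defined on a fixed disc
of radius $>1$. They depend continuously on $\theta'$, and have derivative
$\theta'$ at $0$.

As $\T^n$ is compact, we obtain a relatively compact Borel family of maps
$\gamma_\theta$, defined on a common disc of radius $R''>1$, with
$\gamma_\theta'(0)=\theta$. For $1<c<R''$, the maps
$\zeta\mapsto\gamma_\theta(c\zeta)$ form a family of discs with all slopes equal
to $\log c$. Theorem~\ref{main} applies to this family.
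\end{proof}

The second extends the arithmetic Lefschetz--Nori theorem of \cite{BC}, for
simply connected $V$, to higher dimension.

\begin{cor}
In the setting of Theorem~\ref{simplex}, suppose that $V$ is simply connected,
that $\avol(\ov L)>0$, and that both components of $\alpha$ factor through a
normal open subscheme $U\subseteq\X$. Then the \'etale fundamental group of $U$
is finite, of order at most
$T_\sigma(\ov L)^{d+1}/(\Pi\cdot\avol(\ov L))$.
\end{cor}

\begin{proof}
Let $Y\to U$ be a connected finite \'etale cover. By Hensel's lemma and
Minkowski's theorem, every finite \'etale cover of $\Spec\Z[[x]]$ splits, so
$\widehat\alpha$ lifts to $Y$. Since $V$ is simply connected, the map
$V\to U(\C)$ has a lift through the same point of $Y(\C)$. The two lifts induce
the same $\C[[x]]$-point, because $Y\to U$ is \'etale. As $Y$ is integral and
finite over $U$, we get $\Q(\X)\subseteq\Q(Y)\subseteq\M$. The degree of the
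cover is therefore at most $\deg\alpha$, and (\ref{eq_simplex}) applies.
\end{proof}

\section{Series with denominators}

We now work on affine space, and allow denominators. Let $\varphi$ be a
holomorphic map from a neighborhood of the closed unit polydisc to $\C^n$, with
$\varphi(0)=0$. We assume that $d\varphi(0)$ is lower triangular, with diagonal
entries of absolute values $e^{\rho_i}$. We take for $V$ a polydisc of radius
slightly larger than $1$, with formal coordinates $x_i=\varphi_i$ at the
origin. The discs $\zeta\mapsto\zeta\theta$, for $\theta\in\T^n$, form a family
with slopes $\rho$, whose boundary measure $\nu$ is the Haar measure of $\T^n$.
We need a version of Lemma~\ref{schwarz} for determinants.

\begin{lem}\label{det}
Let $g_1,\dots,g_M$ be nonzero holomorphic functions on $V$ with distinct
initial exponents, and let $q$ be a continuous real function on $\T^n$. Then
\[
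\sum_{j=1}^Mw_\rho(g_j)\leq M\int q\,d\nu+
\log\max_{p_1,\dots,p_M\in\T^n}|\det(g_i(p_j))|\,e^{-\sum_jq(p_j)}.
\]
\end{lem}

\begin{proof}
We use induction on $M$, the case $M=0$ being trivial. We may assume that $g_1$
has the smallest initial exponent. By induction, there are points
$p_2,\dots,p_M$ for which $A=\det(g_i(p_j))_{i,j\geq2}$ satisfies
\[
\sum_{j\geq2}w_\rho(g_j)\leq(M-1)\int q\,d\nu+\log|A|-\sum_{j\geq2}q(p_j).
\]
In particular $A\neq0$. Regard $g=\det(g_i(p_j))_{i,j\geq1}$ as a function of
$p_1\in V$. It is the sum of $Ag_1$ and a linear combination of
$g_2,\dots,g_M$, so $\ini(g)=A\ini(g_1)$. Lemma~\ref{schwarz}, for the trivial
bundle, gives
\[
\log|A|+w_\rho(g_1)\leq\int\log|g|\,d\nu\leq
\int q\,d\nu+\log\max_{\T^n}|g|e^{-q}.
\]
Adding the two inequalities completes the induction.
\end{proof}

We next define the invariant that replaces the Bost--Charles integral. Let
$P\subset\R_+^n$ be a convex body of volume $1/n!$. Put
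$N_k=\#(kP\cap\Z^n)$, so that $N_k\sim k^n/n!$. For a continuous function
$q\colon\T^n\to\R$, let
\[
W_k(q)=\max_{p_1,\dots,p_{N_k}\in\T^n}
\big|\det\big(\varphi(p_j)^c\big)\big|\,e^{-k\sum_jq(p_j)},
\]
where the rows of the determinant are indexed by $c\in kP\cap\Z^n$. We set
\[
B(\varphi)=\frac{n+1}{n}\,\inf_{P,\,q}\Big(\int q\,d\nu+
\limsup_{k\to\infty}\frac{\log W_k(q)}{kN_k}\Big).
\]
This is a Legendre transform of a weighted transfinite diameter, of the kind
studied in \cite{BB}. Each choice of $P$ and $q$ gives an upper bound for it.

The denominators are described by the following data. Let $(D_a)_{a\in\N^n}$
be positive integers such that $D_a$ divides $D_{a+c}$ for all $c\in\N^n$, and
\[
\log D_a\leq b\cdot a+o(|a|)
\]
for some $b\in\R_+^n$. Suppose that $\rho-b=r\omega$, with $r>0$ and
$\omega\in\R_{>0}^n$. Finally, let $0\leq e_1\leq\dots\leq e_m<r$ be integers,
and put
\[
\tau=\sum_{l=1}^me_l\left(\Big(\frac lm\Big)^{1+1/n}-
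\Big(\frac{l-1}m\Big)^{1+1/n}\right).
\]

\begin{thm}\label{holonomy}
Let $f_1,\dots,f_m\in\Q[[x]]$ be linearly independent over $\Q(x)$, and suppose
that each $f_l\circ\varphi$ is meromorphic near the closed unit polydisc. If
the denominator of the coefficient of $x^a$ in $f_l$ divides
$D_a\,[1,\dots,\omega\cdot a]^{e_l}$ for all $a$ and $l$, then
\begin{equation}\label{eq_hol}
(m\,\omega_1\cdots\omega_n)^{1/n}\,(r-\tau)\leq B(\varphi).
\end{equation}
\end{thm}

Theorem~\ref{intro2} is the case $D_a=[1,\dots,b\cdot a]$, $r=1$ and $e_l=0$.
Here, and in the proof, we use the prime number theorem in the form
$\log[1,\dots,t]=t+o(t)$.

\begin{proof}
Fix $\eta$ with $0<\eta<r-e_m$. Choose $P$ and $q$ such that, for large $k$,
\begin{equation}\label{choice}
\int q\,d\nu+\frac{\log W_k(q)}{kN_k}\leq\frac n{n+1}\big(B(\varphi)+\eta\big).
\end{equation}
After shrinking $V$, we may regard the $f_l$ as meromorphic functions on $V$.
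Since $V$ is a polydisc, there is a nonzero holomorphic function $h$ on $V$
such that each $hf_l$ is holomorphic, and bounded by $1$ on $\T^n$.

Put $M=mN_k$. The $M$ series $x^cf_l$, with $c\in kP\cap\Z^n$, are linearly
independent over $\Q$. Gaussian elimination transforms them, by a matrix of
determinant $\pm1$, into series $G_1,\dots,G_M$ with distinct initial exponents
$a_1,\dots,a_M$. Let $\Delta$ be the determinant of the matrix formed by the
coefficients of the $x^cf_l$ at these exponents. The corresponding matrix for
the $G_j$ is triangular, up to reordering. Hence $\Delta\neq0$, and
\[
\sum_jw_\rho(G_j)=\log|\Delta|+\sum_j\rho\cdot a_j.
\]
We estimate this sum from both sides. The implied constants below do not
depend on $k$.

For the upper bound, apply Lemma~\ref{det} to the functions $hG_j$ and the
weight $kq$. Up to sign, the determinant in the lemma is that of the functions
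$x^c\,hf_l$. Expand it along the $m$ blocks of rows given by $l$. There are at
most $m^M$ terms. Each of them is a product of values of the $hf_l$ and of $m$
determinants $\det(\varphi(p_j)^c)$, taken over the parts of a partition of the
$M$ points. The weighted maximum in the lemma is thus at most $m^MW_k(q)^m$.
Using $w_\rho(hG_j)=w_\rho(h)+w_\rho(G_j)$ and (\ref{choice}), we get
\begin{equation}\label{upper}
\sum_jw_\rho(G_j)\leq\frac n{n+1}\big(B(\varphi)+\eta\big)kM+O(M).
\end{equation}

For the lower bound, number the exponents so that $t_j=\omega\cdot a_j$ is
nondecreasing, and put $\epsilon_j=e_l$ for $(l-1)N_k<j\leq lN_k$. The
denominator of the coefficient of $x^{a_j}$ in $x^cf_l$ divides
$D_{a_j}[1,\dots,t_j]^{e_l}$. For each prime $p$, the $p$-adic order of
$[1,\dots,t_j]$ is nondecreasing in $j$. The rearrangement inequality, applied
to each term in the expansion of $\Delta$, therefore shows that
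\[
\Delta\cdot\prod_jD_{a_j}[1,\dots,t_j]^{\epsilon_j}
\]
is an integer. It is nonzero, and
\[
\log\big(D_{a_j}[1,\dots,t_j]^{\epsilon_j}\big)\leq
b\cdot a_j+(\epsilon_j+\eta)t_j+O(1).
\]
Since $\rho-b=r\omega$, we deduce that
\[
\sum_jw_\rho(G_j)\geq\sum_j(r-\epsilon_j-\eta)\,t_j-O(M).
\]

The disjoint unit cubes $a_i+[0,1)^n$, for $i\leq j$, lie in the simplex
\[
\{y\in\R_+^n\mid\omega\cdot y\leq t_j+\omega_1+\dots+\omega_n\}.
\]
Comparing volumes gives
$t_j\geq(n!\,\omega_1\cdots\omega_n\,j)^{1/n}-\sum_i\omega_i$. The coefficients
$r-\epsilon_j-\eta$ are positive. Bounding the sum of $j^{1/n}$ over each block
from below by the corresponding integral, we obtain
\begin{equation}\label{lower}
\sum_jw_\rho(G_j)\geq\frac n{n+1}(r-\tau-\eta)
(n!\,\omega_1\cdots\omega_n\,M)^{1/n}M-O(M).
\end{equation}

Finally, $n!\,M\sim mk^n$. We compare (\ref{upper}) with (\ref{lower}), divide
by $kM$, and let first $k\to\infty$ and then $\eta\to0$. This proves
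(\ref{eq_hol}).
\end{proof}

A particular choice of weight makes the bound explicit, and shows that series
with these properties satisfy differential equations.

\begin{cor}\label{explicit}
For all $R_1,\dots,R_n>0$,
\begin{equation}\label{eq_explicit}
B(\varphi)\leq\frac1n\sum_{i=1}^n\log R_i+\frac{n+1}n
\int\log\max\Big\{1,\frac{|\varphi_1|}{R_1},\dots,
\frac{|\varphi_n|}{R_n}\Big\}\,d\nu.
\end{equation}
Suppose moreover that $b_i<\rho_i$ for all $i$. Let $f\in\Q[[x]]$ be such that
$f\circ\varphi$ is meromorphic near the closed unit polydisc, and the
denominator of the coefficient of $x^a$ divides $D_a$ for all $a$. Then the
partial derivatives of $f$ of all orders span a $\Q(x)$-vector space of
dimension at most $B(\varphi)^n/\prod_i(\rho_i-b_i)$.
\end{cor}

\begin{proof}
Let $P$ be the standard simplex, and let $q$ be the integrand in
(\ref{eq_explicit}). For $|c|\leq k$ we have $|\varphi^c|e^{-kq}\leq R^c$.
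Each coordinate of $c$ has mean value $k/(n+1)$ on $kP\cap\Z^n$, so
\[
W_k(q)\leq N_k!\,(R_1\cdots R_n)^{kN_k/(n+1)}.
\]
Since $\log N_k!=o(kN_k)$, this gives (\ref{eq_explicit}).

The Jacobian of $\varphi$ is not identically zero, so by the chain rule every
derivative of $f$ is meromorphic on $V$. Any finite set of derivatives has
denominators dividing $D_{a+c}$, for a fixed $c\in\N^n$. The sequence
$(D_{a+c})_a$ satisfies the same hypotheses as $(D_a)_a$, and we conclude by
Theorem~\ref{holonomy}, with $r=1$ and $e_l=0$.
\end{proof}

\begin{rmk}
When $n=1$, we have
$B(\varphi)=\iint_{\T^2}\log|\varphi(z)-\varphi(z')|$. To see this, write
$I(\mu,\mu')=\iint\log|x-y|\,d\mu\,d\mu'$ and $\mu_0=\varphi_*\nu$. Take
$P=[0,1]$, and the continuous weight $q(z)=\int\log|\varphi(z)-y|\,d\mu_0(y)$.
By the weighted Fekete--Szeg\H{o} theorem \cite[Chapter~III]{ST},
$\log W_k(q)/(kN_k)$ tends to the supremum of
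$\frac12I(\mu,\mu)-I(\mu,\mu_0)$ over the probability measures on
$\varphi(\T)$. As $I$ is negative semidefinite on measures of total mass zero,
this supremum is $-\frac12I(\mu_0,\mu_0)$. Hence $B(\varphi)\leq I(\mu_0,\mu_0)$.
The reverse inequality follows, for any $P$ and $q$, by integrating the
logarithm of the weighted determinant against $\nu^{N_k}$, and using
$\int\log|\varphi|\,d\nu\geq\rho_1>0$. Also,
$\tau=m^{-2}\sum_l(2l-1)e_l$. Thus for $n=1$, Theorem~\ref{holonomy} recovers
the bound of \cite{CDT2} for denominators of this shape.
\end{rmk}

\begin{rmk}
The constant in (\ref{eq_intro2}) is optimal, also for large $m$. Let
$\varphi_i(z)=Rz_i+(Rz_i)^\ell$, with $\ell\geq2$ and $R>1$. Let
$y_i\in x_i\Z[[x_i]]$ be the solution of $y_i+y_i^\ell=x_i$. The $m=\ell^n$
monomials $y^a$ with $0\leq a_i<\ell$ satisfy the hypotheses, with $b=0$ and
$\rho_i=\log R$. Taking $R_i=2R^\ell$ in (\ref{eq_explicit}) gives
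$B(\varphi)\leq\ell\log R+\log2$. The right hand side of (\ref{eq_intro2})
therefore tends to $m$ as $R\to\infty$.
\end{rmk}

Two features of the one-dimensional theory do not survive in higher dimension.
The first is P\'olya's theorem, by which a series with integer coefficients is
rational if it extends to the image of an injective $\varphi$ with
$|\varphi'(0)|>1$. There are injective holomorphic maps $\C^2\to\C^2$ whose
image misses a line \cite{Ni}. Composing such a map with affine transformations
on both sides, we obtain an injective $\varphi$ that misses the line
$x_1=-1/4$, with $\varphi(0)=0$ and with $d\varphi(0)$ an arbitrarily large
multiple of the identity. The irrational series $\sqrt{1+4x_1}\in\Z[[x]]$ is
holomorphic on its image.

The second is the theorem of Bost and Charles that, for $n=1$, the ring of
regular functions on a pseudoconcave formal-analytic surface is a finitely
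generated $\Z$-algebra. Choose twelve distinct rational points on a plane cubic
of positive rank, whose sum is not torsion (the origin being a flex). Let $Y$
be the blow-up of $\P^2$ at these points, and let $L=4H-E_1-\dots-E_{12}$. By
Zariski's example \cite[\S2.3.A]{Laz}, the ring $\bigoplus_kH^0(Y,L^k)$ is not
finitely generated. Choose rational affine coordinates $x_1,x_2$ such that the
closed bidisc of radius $2$ contains none of the twelve points. Let $x_3$ be the
fiber coordinate on $L^{-1}$ given by the fourth power of the equation of the
line at infinity. Take for $V$ a disc bundle in $L^{-1}$ that contains the
closed polydisc of radius $2$, so that we have slopes $\log2$. A series in
$\Z[[x]]$ that is holomorphic on $V$ is a polynomial, and its coefficient of
$x_3^k$ is a section of $L^k$. Conversely, each $H^0(Y,L^k)$ has a basis of forms
with integer coefficients. The complexification of the ring of regular functions
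is therefore $\bigoplus_kH^0(Y,L^k)$. Hence this ring is not finitely generated,
although by Theorem~\ref{main} the field $\M$ is.

\end{document}
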